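# Shintani domains, covolumes and the Kontsevich–Zagier rules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich and Zagier conjecture that every equality between periods follows from additivity, change of variables and the Newton–Leibniz formula. We prove this for the classical volume formulas of arithmetic groups. For the units of a totally real field, this answers a question of Colmez. For any simply connected semisimple group over $\mathbf Q$, we show that the three rules transform the covolume of any arithmetic subgroup into the product of an algebraic number, a power of $\pi$ and regulators. In particular, $\mathrm{vol}(\mathrm{SL}_N(\mathbf Z)\backslash\mathrm{SL}_N(\mathbf R))=\zeta(2)\cdots\zeta(N)$ follows from finitely many applications of the rules.

## Introduction

Let $F$ be a totally real field of degree $n$. Colmez [Co] derives the class number formula of $F$ at $s=0$ from Shintani's method. The regulator enters his proof as the volume cut out by finitely many simplicial cones on the hypersurface of norm $1$. He observes [Co, Rem. 1.4] that the equality of this volume with a determinant of logarithms is an equality of periods. According to Kontsevich and Zagier [KZ], it should follow from elementary manipulations of integrals, and he leaves this open for $n\ge3$.

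Replacing the units by an arithmetic subgroup of a semisimple group brings in zeta values at the other integers. The model is Minkowski's formula
$$\mathrm{vol}\big(\mathrm{SL}_N(\mathbf Z)\backslash\mathrm{SL}_N(\mathbf R)\big)=\zeta(2)\zeta(3)\cdots\zeta(N).\tag{0.1}$$
Both sides are integrals of algebraic forms over semi-algebraic sets. Yet the classical proofs of (0.1) and of its generalisations use infinite sums or products: lattice point counts, Poisson summation, Eisenstein series. We show in this article that the elementary rules suffice, for the units and for all semisimple groups.

### 0.1. Formal periods

We fix $\overline{\mathbf Q}\subset\mathbf C$. Semi-algebraic objects are always defined over $\overline{\mathbf Q}\cap\mathbf R$, and *Nash* means semi-algebraic and $C^\infty$.

Let $\mathcal P$ be the $\overline{\mathbf Q}$-vector space generated by symbols $[D,f]$, with $D\subset\mathbf R^m$ semi-algebraic and $f:D\to\mathbf C$ semi-algebraic and integrable, modulo the following relations.

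* **(R1)** $[D,f]$ is linear in $f$, additive in $D$, and zero if $D$ has measure zero.
* **(R2)** $[u(D),f]=[D,(f\circ u)\,|\det u'|]$ if $u$ is a Nash diffeomorphism between open sets.
* **(R3)** $[D\times[0,1],\partial_tf]=[D,f(\cdot,1)-f(\cdot,0)]$ if $f$ is semi-algebraic, $C^1$ in $t$, and both symbols are defined.

The product of domains and integrands makes $\mathcal P$ a commutative ring, with a complex conjugation $[D,f]\mapsto[D,\bar f]$. Integration is a homomorphism $\mathrm{ev}:\mathcal P\to\mathbf C$, and the conjecture of [KZ] is that it is injective.

We write $x\sim y$ if $x\in\overline{\mathbf Q}^\times y$. Bold letters denote elements of $\mathcal P$. Thus $\boldsymbol\pi=[\mathbf R,\frac1{1+t^2}]$, and $\mathbf{log}\,a$ is the symbol of $\int_1^a\frac{dt}t$. For $k\ge2$, a root of unity $\zeta$ and a primitive Dirichlet character $\psi$ of conductor $f$, we put $x=x_1\cdots x_k$ and
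$$\mathbf{Li}_k(\zeta)=\Big[[0,1[^k,\frac{\zeta}{1-\zeta x}\Big],\qquad \mathbf L(\psi,k)=\Big[[0,1[^k,\frac{\sum_{a=1}^f\psi(a)x^{a-1}}{1-x^f}\Big],\qquad \boldsymbol\zeta(k)=\mathbf L(1,k).$$

### 0.2. Volumes of fundamental domains

Let $\Gamma$ be either a lattice of $\mathbf R_{>0}^r$ consisting of algebraic points, or an arithmetic subgroup of $G(\mathbf Q)$, where $G$ is semisimple and simply connected over $\mathbf Q$.

In the first case a set is *bounded* if it is relatively compact. In the second, a subset of $G(\mathbf R)$ or of the symmetric space $X$ is *bounded* if its image in the Borel–Serre space $\overline X$ is relatively compact. For instance, Siegel sets are bounded.

A *Shintani weight* is a $\mathbf Q$-linear combination $\phi$ of characteristic functions of bounded semi-algebraic sets such that $\sum_{\gamma\in\Gamma}\phi(\gamma x)=1$ for almost all $x$. Shintani's decompositions, the signed domains of [DF] and Minkowski's reduction theory all provide such weights.

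Fix a positive Haar form with algebraic coefficients. Integrating $\phi$ against it defines an element $\mathbf{Vol}$ of $\mathcal P$, which does not depend on $\phi$ (Lemma 1.1).

**Theorem 0.2.** *Let $\eta_1,\dots,\eta_r$ be algebraic points forming a basis of a lattice $\Gamma$ of $\mathbf R_{>0}^r$. For the form $d^*y=\prod_j dy_j/y_j$,*
$$\mathbf{Vol}(\Gamma\backslash\mathbf R_{>0}^r)=\pm\det(\mathbf{log}\,\eta_{i,j}).$$
*Only* (R1) *and* (R2) *are needed.*

Taking $r=n-1$ and forgetting the last embedding of $F$ answers Colmez's question.

Now let $G$ be as above, with maximal $\mathbf Q$-torus $T$ and absolute Weyl group $W$. Put
$$J=\mathrm{Sym}(X^*(T)\otimes\mathbf Q)^W,\qquad J_+/J_+^2=\bigoplus_{k\ge2}V_k .$$
The $V_k$ are representations of $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$; they make up Gross's motive of $G$ [Gr]. Let $V_k^\pm$ be the subspace on which complex conjugation acts by $\pm(-1)^k$. In §2.1 we define the regulator $\mathbf R_k(V_k)\in\mathcal P$. It is a determinant of size $\dim V_k^-$ whose entries are periods of elements of $K_{2k-1}(\overline{\mathbf Q})$.

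**Theorem 0.3.** *Let $\Gamma$ be an arithmetic subgroup of a simply connected semisimple group $G$ over $\mathbf Q$.*

(i) *In $\mathcal P$,*
$$\mathbf{Vol}(\Gamma\backslash G(\mathbf R))\sim\prod_k\boldsymbol\pi^{k\dim V_k^+}\,\mathbf R_k(V_k).$$

(ii) *If each $V_k\otimes\overline{\mathbf Q}$ is a sum of Dirichlet characters $\psi_{k,j}$, then*
$$\mathbf{Vol}(\Gamma\backslash G(\mathbf R))\sim\prod_{k,j}\mathbf L(\psi_{k,j},k).$$

The hypothesis of (ii) holds for every absolutely simple group over $\mathbf Q$ not of type ${}^6D_4$. It also holds for restrictions of scalars of split groups over abelian fields.

If $x\sim y$ and $\mathrm{ev}\,x=\mathrm{ev}\,y\ne0$, then $x=y$. So every numerical volume formula of the above shape holds in $\mathcal P$ with its exact constant. With Langlands's formula [La], this gives the following.

**Corollary 0.4.** (i) *Let $G$ be a simply connected Chevalley group with degrees $k_1,\dots,k_r$, and normalise the Haar form by the Lie algebra of $G$ over $\mathbf Z$. Then*
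$$\mathbf{Vol}(G(\mathbf Z)\backslash G(\mathbf R))=\boldsymbol\zeta(k_1)\cdots\boldsymbol\zeta(k_r).$$
*In particular,* (0.1) *follows from* (R1)–(R3) *for every $N$.*

(ii) *If two groups have isomorphic $V_k$ for all $k$, then any equality between covolumes of arithmetic subgroups of the two groups follows from* (R1)–(R3).

**Remark 0.5.** (i) Beukers, Calabi and Kolk [BCK] gave an elementary derivation of Euler's formula for $\zeta(2k)$. The numerical relation between covolumes and regulators is due to Borel [Bo2], who used anisotropic forms of $\mathrm{SL}_N$.

(ii) The closest earlier work is Goncharov's [Go], which attaches a mixed Tate motive and a $K$-theory class to a hyperbolic manifold of finite volume and odd dimension. The homological part of his construction was extended to $\mathbf Q$-rank one in [KKK]. Proposition 3.2 below extends it to arithmetic groups of any rank. Brown [Br] realised the volumes of Voronoi cells for $\mathrm{GL}_N(\mathbf Z)$ as periods attached to the determinant hypersurface. We assert nothing about individual cells.

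(iii) The equalities of real numbers obtained by applying $\mathrm{ev}$ are known; the content of the theorems is that they hold in $\mathcal P$. Only rational representations $V_k$ occur. So the method does not reach the conjectures of Stark and Gross for a general Hecke character, which are the deeper problem behind [Co].

### 0.3. What is where

Chapter 1 proves Theorem 0.2 by exhibiting a Shintani weight made of boxes. It then constructs a multiplicative de Rham map with values in $\mathcal P$. Chapter 2 computes this map on Borel's invariant forms and relates the result to Dirichlet $L$-values. Chapter 3 factors the volume form, shows that the cusps can be closed in the homology of $G(\mathbf Q)$, and proves Theorem 0.3.

## 1. Formal integration

### 1.1. Notation

Let $M$ be an oriented Nash manifold and $\omega$ a Nash form of top degree. Let $\phi$ be a $\mathbf Q$-linear combination of characteristic functions of semi-algebraic sets, with $\phi\omega$ integrable. A finite Nash atlas defines $[\phi,\omega]\in\mathcal P$. By (R1) and (R2), it is independent of the atlas and invariant under orientation-preserving Nash diffeomorphisms.

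For $G$ as in the introduction, $G(\mathbf R)$ is connected. We denote by:

* $\theta$ a Cartan involution defined over $\overline{\mathbf Q}\cap\mathbf R$, and $\mathfrak g=\mathfrak k\oplus\mathfrak p$ the associated decomposition;
* $K$ the corresponding maximal compact subgroup, which is connected;
* $X=G(\mathbf R)/K$, $d=\dim X$, and $\omega_X$ an invariant volume form with algebraic coefficients.

### 1.2. Shintani weights

**Lemma 1.1.** *If $\omega$ is the invariant form, $\mathbf{Vol}=[\phi,\omega]$ does not depend on the Shintani weight $\phi$. Replacing $\Gamma$ by a subgroup $\Gamma'$ of finite index multiplies it by $[\Gamma:\Gamma']$.*

*Proof.* A bounded set meets only finitely many translates of another one, since $\Gamma$ acts properly on $\mathbf R^r_{>0}$ or on $\overline X$. As the covolume is finite, bounded sets have finite volume. For two weights we therefore have finite sums
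$$[\phi,\omega]=\sum_\gamma[\phi\cdot(\phi'\circ\gamma),\omega]=\sum_\gamma[(\phi\circ\gamma^{-1})\cdot\phi',\omega]=[\phi',\omega].$$
For the second assertion, use the weight $\sum_g\phi\circ g$, where $g$ runs over representatives of $\Gamma/\Gamma'$. ∎

*Proof of Theorem 0.2.* For $a,b>0$, let $I_{a,b}=\mathbf 1_{[a,\infty[}-\mathbf 1_{[ab,\infty[}$. For $\sigma\in S_r$, let $a_{j,\sigma}=\prod_{l<j}\eta_{\sigma(l),j}$. Put
$$\phi(y)=\sum_{\sigma\in S_r}\varepsilon(\sigma)\prod_{j=1}^rI_{a_{j,\sigma},\,\eta_{\sigma(j),j}}(y_j).$$
Dilating each side of each box gives $[\phi,d^*y]=\det(\mathbf{log}\,\eta_{i,j})$. By Lemma 1.1, it suffices to show that $\phi$ or $-\phi$ is a Shintani weight.

We compute the Fourier coefficients of $\sum_\gamma\phi\circ\gamma$. Let $s\in(i\mathbf R)^r$ be such that $y^s=\prod y_j^{s_j}$ is trivial on $\Gamma$, and put $z_{i,j}=\eta_{i,j}^{s_j}$. Since $\prod_ja_{j,\sigma}^{s_j}=\prod_j\prod_{l>j}z_{\sigma(j),l}$, we get
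$$\int\phi(y)\,y^s\,d^*y=\det(u_{i,j}),\qquad u_{i,j}=\frac{z_{i,j}-1}{s_j}\prod_{l>j}z_{i,l},$$
where the fraction is $\log\eta_{i,j}$ if $s_j=0$.

The sum $\sum_js_ju_{i,j}$ telescopes to $\prod_jz_{i,j}-1=0$, so the determinant vanishes if $s\neq0$. For $s=0$ it is the covolume of $\Gamma$ up to sign. Hence $\sum_\gamma\phi\circ\gamma$ is almost everywhere equal to a constant $\pm1$. ∎

Signed tilings of a similar kind, attached to Laplace expansions, were found by Doolittle and McDonough [DM].

### 1.3. The formal de Rham map

Let $M$ be a Nash manifold. A *Nash simplex* is a map $\Delta^m\to M$ that extends to a Nash map on a neighbourhood of $\Delta^m$. Let $C(M)$ be the normalised complex of Nash simplices, with coefficients in $\mathbf Q$. A Nash $m$-form $\alpha$ defines a cochain
$$\mathcal I\alpha:C_m(M)\to\mathcal P,\qquad\sigma\mapsto[\Delta^m,\sigma^*\alpha].$$

**Lemma 1.2.** (i) *The complex $C(M)$ computes $H_*(M,\mathbf Q)$.*

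(ii) *We have $\mathcal I(d\alpha)=\mathcal I\alpha\circ\partial$.*

*Proof.* For (i), use the usual argument for smooth simplices. Barycentric subdivision preserves Nash simplices, so $U\mapsto C(U)$ satisfies Mayer–Vietoris on open sets. It also commutes with increasing unions. If $U$ is convex in a Nash chart, the linear homotopy to an algebraic point shows that $C(U)$ has the homology of a point.

For (ii), pull back by the map $(x_i)\mapsto(x_1,x_1x_2,\dots)$ from the cube onto the simplex. It is a diffeomorphism on the interior. Each facet of the simplex corresponds to exactly one facet of the cube, and the other facets collapse. On the cube, Stokes's formula is a sum of instances of (R3). ∎

Let a discrete group $\Lambda$ act on $M$ by Nash maps, and let $L_\bullet$ be a free resolution of $\mathbf Q$ over $\mathbf Q[\Lambda]$. For a $\mathbf Q$-vector space $A$, the complex $\mathrm{Hom}_\Lambda(L_\bullet\otimes C(M),A)$ computes the equivariant cohomology $H^*_\Lambda(M,A)$. This is $H^*(\Lambda,A)$ if $M$ is contractible.

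A closed invariant Nash form $\alpha$ thus has a class
$$\langle\alpha\rangle\in H^*_\Lambda(M,\mathcal P).$$
This class is functorial in $(\Lambda,M)$. It vanishes if $\alpha$ has an invariant Nash primitive.

**Lemma 1.3.** *We have $\langle\alpha\wedge\beta\rangle=\langle\alpha\rangle\cup\langle\beta\rangle$.*

*Proof.* The shuffle map $C(M)\otimes C(M)\to C(M\times M)$ is an equivariant quasi-isomorphism, given by triangulating products of simplices. By (R1) and the definition of the product in $\mathcal P$, it pulls $\mathcal I(\mathrm{pr}_1^*\alpha\wedge\mathrm{pr}_2^*\beta)$ back to $\mathcal I\alpha\otimes\mathcal I\beta$. So the class of this form in $H^*_{\Lambda\times\Lambda}(M\times M,\mathcal P)$ is the cross product of $\langle\alpha\rangle$ and $\langle\beta\rangle$. Now restrict to the diagonal. ∎

Suppose that $M$ is oriented, and let $\sigma$ be a Nash simplex of top dimension. The local degree $\deg_\sigma$ is a locally constant function on $M\smallsetminus\sigma(\partial\Delta)$. Up to a null set, the regular locus of $\sigma$ is a finite disjoint union of semi-algebraic open sets on which $\sigma$ is a diffeomorphism. Hence, for $\omega$ of top degree, (R2) gives
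$$\mathcal I\omega(\sigma)=[\deg_\sigma,\omega].\tag{1.4}$$

### 1.4. Characteristic forms

**Lemma 1.5.** *Let $S\to M$ be a $\Lambda$-equivariant Nash $\mathrm U(1)$-bundle, with $M$ connected. If $\Omega$ is the curvature of an invariant Nash connection $\vartheta$, then $\langle\Omega\rangle\in2i\boldsymbol\pi\,H^2_\Lambda(M,\mathbf Q)$.*

*Proof.* By Lemma 1.2, $(\mathcal I\Omega,\mathcal I\vartheta)$ is a cocycle on the mapping cone of $S\to M$. By the Thom isomorphism, its equivariant class is $a$ times the Thom class, for some $a\in\mathcal P$. Restricting to the fibre over an algebraic point shows that $\pm a$ is the symbol of $\oint dz/z$. The substitution $z=\frac{1+it}{1-it}$ turns this into $2i\boldsymbol\pi$. ∎

Let $A^{2m}$ be the space of invariant $2m$-forms on $X$ obtained as follows. Take a $K$-invariant polynomial of degree $m$ on $\mathfrak k$, with coefficients in $\overline{\mathbf Q}$, and evaluate it on the curvature of the canonical connection of $G(\mathbf R)\to X$.

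**Proposition 1.6.** (i) *If $a\in A^{2m}$, then $\langle a\rangle\in H^{2m}(G(\mathbf Q),\overline{\mathbf Q}\boldsymbol\pi^m)$.*

(ii) *We have $\mathbf{Vol}(K)\sim\boldsymbol\pi^{(\dim K+\mathrm{rk}\,K)/2}$.*

*Proof.* Let $T_K$ be a semi-algebraic maximal torus of $K$, and let $M=G(\mathbf R)/T_K$.

(i) Over $M$, the structure group reduces to $T_K$. The Chern–Weil transgression formula then writes the pull-back of $a$ as the differential of an invariant Nash form, plus a polynomial of degree $m$ in the curvatures of homogeneous circle bundles. By Lemmas 1.3 and 1.5, the image of $\langle a\rangle$ in $H^{2m}_{G(\mathbf Q)}(M,\mathcal P/\overline{\mathbf Q}\boldsymbol\pi^m)$ is zero. By the splitting principle, pull-back along a bundle with fibre $K/T_K$ is injective for coefficients in a $\mathbf Q$-vector space. This proves (i).

(ii) A semi-algebraic section of $K\to K/T_K$ gives $\mathbf{Vol}(K)\sim\boldsymbol\pi^{\mathrm{rk}\,K}\,\mathbf{Vol}(K/T_K)$. The volume form of $K/T_K$ is an algebraic multiple of the top power of the curvature attached to a regular character of $T_K$. Apply Lemmas 1.3 and 1.5 with $\Lambda=1$, and apply (1.4) to a fundamental cycle. ∎

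## 2. Formal regulators

Throughout this chapter, $k\ge2$.

### 2.1. Formal periods of motives

Let $F\subset\overline{\mathbf Q}$ be a number field. We use homological motives with rational coefficients, and the following facts.

* The category $\mathrm{DM}^{\rm eff}(F,\mathbf Q)$ is obtained from complexes of presheaves of $\mathbf Q$-vector spaces on smooth affine $F$-schemes by imposing étale descent and $\mathbf A^1$-invariance [Ay, App. B]. It embeds fully faithfully in $\mathrm{DM}(F,\mathbf Q)$ [Vo].
* Geometric motives have Betti and de Rham realisations, with a functorial Hodge filtration extending Deligne's [Hu], [DG].
* The group $\mathcal K_k(F):=\mathrm{Hom}(\mathbf Q,\mathbf Q(k)[1])$ is $K_{2k-1}(F)\otimes\mathbf Q$, and it satisfies Galois descent [DG].

We put $\mathcal K_k=\varinjlim_F\mathcal K_k(F)$.

By Lemma 1.2, $\mathcal I$ is a morphism of complexes of presheaves
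$$\Omega^*(Y/F)\longrightarrow\mathrm{Hom}\big(C(Y(\mathbf C)),\mathcal P\big).$$
Both complexes satisfy descent and homotopy invariance. By the first fact, every effective motive $M$ therefore has a functorial pairing
$$H^i_{\rm dR}(M)\times H_i^{\rm B}(M)\to\mathcal P$$
lifting the usual one. As $\mathbf Q(k)[k]$ is a direct factor of the motive of $\mathbf G_m^k$, the canonical generator of $H^0_{\rm dR}(\mathbf Q(k))$ has formal periods $\mathbf Q\,(2i\boldsymbol\pi)^k$.

An element $\xi\in\mathcal K_k(F)$ defines an extension $\mathbf Q(k)\to E_\xi\to\mathbf Q$. The canonical generator has a unique lift $\eta_\xi\in\mathrm{Fil}^kH^0_{\rm dR}(E_\xi)$. Pairing it with a Betti lift of $1\in\mathbf Q$ gives
$$\mathbf{per}(\xi)\in\mathcal P/\mathbf Q\,(2i\boldsymbol\pi)^k.$$
By functoriality this is linear in $\xi$, and it does not change if $F$ is enlarged. We obtain a linear map
$$\mathbf r_k:\mathcal K_k\to\mathcal P,\qquad\mathbf r_k=\tfrac12\big(\mathbf{per}-(-1)^k\,\overline{\mathbf{per}}\big).$$

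The map $\mathrm{ev}\circ\mathbf r_k$ is Beilinson's regulator. Borel's theorem [Bo1], together with the comparison of regulators (see [Bu], [DG]), states that $\xi\mapsto(\mathrm{ev}\,\mathbf r_k(\sigma\xi))_\sigma$ induces an isomorphism
$$\mathcal K_k(F)\otimes\mathbf C\ \cong\ \big\{(x_\sigma)_{\sigma:F\to\overline{\mathbf Q}}\ :\ x_{\bar\sigma}=(-1)^{k-1}x_\sigma\big\}.\tag{2.1}$$

Let $V$ be an Artin representation over $\overline{\mathbf Q}$. Let $(v_j)$ be a basis of the subspace $V^-$ on which complex conjugation acts by $(-1)^{k-1}$. Let $(\varphi_i)$ be a basis of $\mathrm{Hom}_{\rm Gal}(V,\mathcal K_k\otimes\overline{\mathbf Q})$, where the Galois group acts only on $\mathcal K_k$. By (2.1) and Frobenius reciprocity, the two bases have the same size, and
$$\mathbf R_k(V):=\det\big(\mathbf r_k(\varphi_i(v_j))\big)$$
has nonzero value. This element is well defined up to $\sim$, and it is multiplicative in direct sums. For $V$ defined over $\mathbf Q$, we first extend scalars.

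### 2.2. Borel's forms

Let $X_N$ be the space of positive definite Hermitian forms on $\mathbf C^N$. It carries the closed $\mathrm{GL}_N(\mathbf C)$-invariant Nash form $b_k=\mathrm{tr}\,(h^{-1}dh)^{2k-1}$.

**Proposition 2.2.** *There is a Galois-equivariant linear map $\mu:H_{2k-1}(\mathrm{GL}_N(\overline{\mathbf Q}),\mathbf Q)\to\mathcal K_k$ such that $\langle b_k\rangle=\mathbf r_k\circ\mu$.*

*Proof.* We follow the Chern–Simons comparison of the regulators of Borel and Beilinson, using Dupont's simplicial forms [Du], and keep every step inside $\mathcal P$. Put $H=\mathrm{GL}_N$ and $\Lambda=H(F)$. Signs written $\pm$ depend only on $k$.

*The motivic class.* Let $B_p=H\backslash H^{p+1}$ be the simplicial classifying scheme. On $\Delta^p\times B_p$, the universal bundle has the connection $\nabla=\sum_it_i\,g_i\circ d\circ g_i^{-1}$. If $R$ is its curvature, put
$$\Omega_p=\int_{\Delta^p}\mathrm{tr}\,R^k\in\Omega^{2k-p}(B_p/\mathbf Q).$$
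Each term of $R$ contains at most one $dt_i$, so $\Omega_p=0$ for $p>k$. The family $\Omega=(\Omega_p)$ is a cocycle representing $\pm k!$ times the de Rham Chern character in degree $2k$.

The motive $M(B)$ is that of the infinite Grassmannian [MV]. So there is a morphism $M(B)\to\mathbf Q(k)[2k]$, defined over $\mathbf Q$, which pulls the canonical generator back to the class of $\Omega$. A cycle $z$ of degree $2k-1$ in the bar complex of $\Lambda$ gives a morphism $\mathbf Q[2k-1]\to M(B)$ over $F$. The composite is an element $\xi(z)\in\mathcal K_k(F)$. It is linear and Galois-equivariant in the class of $z$.

*Its period.* Let $M_z$ be the cone of $z$. We may truncate $B$ in large degree to make $M_z$ geometric. The morphism above extends to $M_z\to E_{\xi(z)}[2k]$. We claim that $\eta_{\xi(z)}$ pulls back to the class of the cocycle $(\Omega,0)$.

Both classes lift that of $\Omega$, so their difference comes from $H^{2k}_{\rm dR}(\mathbf Q[2k])=F$. As $H$ is reductive, $H^i(B,\mathcal O)=0$ for $i>0$. Hence $H^{2k}_{\rm dR}(M_z)\to H^{2k}(M_z,\mathcal O)=F$ is a retraction onto this line. It kills $\mathrm{Fil}^k$, and it kills $(\Omega,0)$, which has no component of form degree $0$. This proves the claim. Consequently
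$$\mathbf{per}\,\xi(z)=\pm\,\mathcal I\Omega(c)$$
for any chain $c$ of the total complex of $C(B_\bullet(\mathbf C))$ with $\partial c=z$.

*Transgression.* Let $B'_p=H(\mathbf C)\backslash(H(\mathbf C)^{p+1}\times X_N)$. Over $\Delta^p\times B'_p$, the universal bundle has a tautological Hermitian metric. Let $\nabla^*$ be the connection adjoint to $\nabla$, and $R_s$ the curvature of $(1-s)\nabla+s\nabla^*$. Put
$$\tau_p=k\int_{\Delta^p}\int_0^1\mathrm{tr}\big((\nabla-\nabla^*)R_s^{k-1}\big)\,ds .$$
The integrand is polynomial in $s$ and the $t_i$, so $\tau_p$ is a Nash form. The curvature of $\nabla^*$ is minus the adjoint of $R$. The total differential of $\tau=(\tau_p)$ is therefore $\Omega-(-1)^k\overline\Omega$.

Restrict to $B''_p=\Lambda\backslash(\Lambda^{p+1}\times X_N)$. There the $g_i$ are locally constant, so
$$\nabla=d,\qquad\nabla^*=d+h^{-1}dh,\qquad R_s=(s^2-s)(h^{-1}dh)^2.$$
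Thus $\tau_p$ restricts to $0$ for $p>0$, and $\tau_0$ restricts to $q\,b_k$, with $q\in\mathbf Q^\times$ depending only on $k$.

As $X_N$ is contractible, $z$ lifts to a cycle $z''$ of the total complex of $C(B''_\bullet)$. The space $B'_\bullet$ has the homology of $B\mathrm U(N)$, so $z''$ is the boundary of a Nash chain $c'$ of $B'_\bullet$. Take for $c$ the projection of $c'$. Lemma 1.2 (ii) gives
$$2\,\mathbf r_k(\xi(z))=\pm\,\mathcal I\big(\Omega-(-1)^k\overline\Omega\big)(c')=\pm\,\mathcal I\tau(z'')=\pm\,q\,\langle b_k\rangle(z).$$
We can therefore take $\mu(z)=\pm2q^{-1}\xi(z)$. ∎

### 2.3. Dirichlet $L$-values

**Lemma 2.3.** *For each root of unity $\zeta\ne1$ there is $\xi_\zeta\in\mathcal K_k$ such that $\mathbf{per}(\xi_\zeta)=\mathbf{Li}_k(\zeta)$, and $\sigma\xi_\zeta=\xi_{\sigma\zeta}$ for all $\sigma\in\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$.*

*Proof.* Let $Z\subset\mathbf A^k$ be the hypersurface $\zeta x_1\cdots x_k=1$, and let $U$ be its complement. Let $M$ be the motive of $U$ relative to the hyperplanes $x_i=0$ and $x_i=1$, shifted by $[-k]$.

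By Dupont and Fresán [DFr], the Gysin triangle presents $M$ as an extension of $\mathbf Q$ by $\mathrm{Sym}^{k-1}(\mathrm{Kum})(1)$, where $\mathrm{Kum}$ is the Kummer extension of $\mathbf Q$ by $\mathbf Q(1)$ attached to $\zeta$. Since $\zeta$ is torsion, $\mathrm{Kum}$ splits. The subobject is thus $M'=\mathbf Q(1)\oplus\cdots\oplus\mathbf Q(k)$.

The form
$$\omega_\zeta=\frac{\zeta\,dx_1\cdots dx_k}{1-\zeta x_1\cdots x_k}=-d\log(1-\zeta x_1\cdots x_k)\wedge\frac{dx_2}{x_2}\wedge\cdots\wedge\frac{dx_k}{x_k}$$
is regular on $U$, logarithmic, and of top degree. So it defines a class in $\mathrm{Fil}^kH^0_{\rm dR}(M)$. Its integral over the tube around the compact torus of $Z$ is $\pm(2i\pi)^k$.

Hence there is a unique morphism $M'\to\mathbf Q(k)$ pulling the canonical generator back to $\omega_\zeta$. Let $\xi_\zeta$ be the push-out of $M$ along it. Uniqueness gives the Galois equivariance. Finally, the cube $[0,1]^k$ is a relative cycle of $U(\mathbf C)$ lifting $1\in\mathbf Q$, and its pairing with $\omega_\zeta$ is $\mathbf{Li}_k(\zeta)$. ∎

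We view a Dirichlet character as a Galois character through the action on roots of unity.

**Proposition 2.4.** *Let $\psi$ be a primitive Dirichlet character.*

(i) *If $\psi(-1)=(-1)^{k-1}$, then $\mathbf L(\psi,k)\sim\mathbf R_k(\psi)$.*

(ii) *If $\psi(-1)=(-1)^k$, then $\mathbf L(\psi,k)\sim\boldsymbol\pi^k$.*

*Proof.* If the conductor $f$ is $>1$, let $\zeta=e^{2i\pi/f}$ and let $a$ run over $(\mathbf Z/f)^\times$. If $f=1$, let $\zeta=-1$ and $a=1$. In both cases,
$$\sum_a\overline\psi(a)\,\mathbf{Li}_k(\zeta^a)\sim\mathbf L(\psi,k).\tag{2.5}$$
For $f>1$, the two integrands differ by a Gauss sum. For $f=1$, the substitution $x_i\mapsto x_i^2$ gives $\mathbf{Li}_k(1)+\mathbf{Li}_k(-1)=2^{1-k}\mathbf{Li}_k(1)$.

In case (i), the element $\sum_a\overline\psi(a)\xi_{\zeta^a}$ lies in the $\psi$-eigenspace of $\mathcal K_k\otimes\overline{\mathbf Q}$, which is a line. Its image under $\mathbf r_k$ is the left side of (2.5), whose value is nonzero. This proves (i).

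The map $\mathbf r_k$ kills all conjugates of $\xi_\zeta+(-1)^k\xi_{\zeta^{-1}}$, so this element is zero by (2.1). Hence $\mathbf{Li}_k(\zeta^a)+(-1)^k\mathbf{Li}_k(\zeta^{-a})\in\mathbf Q\,(2i\boldsymbol\pi)^k$ for all $a$. Part (ii) now follows from (2.5), since $L(\psi,k)\ne0$. ∎

## 3. Covolumes of arithmetic groups

### 3.1. The class of the volume form

We identify $J\otimes\overline{\mathbf Q}$ with the algebra of invariant polynomials on $\mathfrak g$. For a representation $\rho$ of $G$ over $\overline{\mathbf Q}$, put $P_\rho(x)=\mathrm{tr}\,\rho(x)^k$. These polynomials span the degree $k$ part of $J$ over $\mathbf Q$, and $\sigma P_\rho=P_{{}^\sigma\!\rho}$ for $\sigma$ in the Galois group.

Choose a Hermitian form with algebraic coefficients for which $\rho(\mathfrak k)$ is skew-Hermitian and $\rho(\mathfrak p)$ is Hermitian. It identifies $\rho\circ\theta$ with the dual of $\overline\rho$. Hence $V_k^\pm$ is the $\pm1$ eigenspace of $\theta$.

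Let $\vartheta$ be the $\mathfrak p$-component of the Maurer–Cartan form. For $P$ invariant of degree $k$, put
$$\beta(P)=P(\vartheta,[\vartheta,\vartheta],\dots,[\vartheta,\vartheta]).$$
This is an invariant, hence closed, $(2k-1)$-form on $X$. By the Jacobi identity, an invariant polynomial of positive degree vanishes on $[\vartheta,\vartheta]$. So $\beta$ factors through $V_k$.

We use Cartan's theorem on the cohomology of compact symmetric spaces [Ca], [GHV], in the following form. *The algebra of invariant forms on $X$ is the tensor product of $A=\bigoplus_mA^{2m}$ and the exterior algebra on $\bigoplus_kV_k^-$, the latter embedded by $\beta$. Moreover $\sum_k\dim V_k^+=\mathrm{rk}\,K$.*

Define $m$ by $2m=d-\sum_k(2k-1)\dim V_k^-$.

**Proposition 3.1.** *The class $\langle\omega_X\rangle:H_d(G(\mathbf Q),\mathbf Q)\to\mathcal P$ takes its values in $\overline{\mathbf Q}\,\boldsymbol\pi^m\prod_k\mathbf R_k(V_k)$.*

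*Proof.* The Hermitian form chosen above gives a $\rho$-equivariant Nash map $X\to X_N$. It pulls $b_k$ back to $q\,\beta(P_\rho)$, where $q\in\mathbf Q^\times$ depends only on $k$. For $z\in H_{2k-1}(G(\mathbf Q),\mathbf Q)$, Proposition 2.2 thus gives
$$\langle\beta(P_\rho)\rangle(z)=\mathbf r_k\big(q^{-1}\mu(\rho_*z)\big).$$

Suppose that $\sum n_iP_{\rho_i}$ is zero in $V_k$, with $n_i\in\mathbf Q$. The same is true of its conjugates, so $\mathbf r_k$ kills all conjugates of $\sum n_i\,\mu(\rho_{i*}z)$. By (2.1), this element is zero. Therefore $P_\rho\mapsto q^{-1}\mu(\rho_*z)$ defines an element $\varphi_z$ of $\mathrm{Hom}_{\rm Gal}(V_k,\mathcal K_k)$.

Write $\varphi_z=\sum_ie_{k,i}(z)\varphi_i$ in a fixed basis. The $e_{k,i}$ are classes in $H^{2k-1}(G(\mathbf Q),\mathbf Q)$, and
$$\langle\beta(v)\rangle=\sum_i\mathbf r_k(\varphi_i(v))\,e_{k,i}\qquad(v\in V_k).$$
These classes have odd degree. So if $(v_{k,j})_j$ is a basis of $V_k^-$, then
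$$\prod_j\langle\beta(v_{k,j})\rangle=\mathbf R_k(V_k)\prod_ie_{k,i}.$$

By Cartan's theorem, $\omega_X=a\wedge\bigwedge_{k,j}\beta(v_{k,j})$ for some $a\in A^{2m}$. We conclude by Lemma 1.3 and Proposition 1.6 (i). ∎

### 3.2. Closing the cusps

If $\Gamma\backslash X$ is compact, its fundamental class gives an element of $H_d(G(\mathbf Q),\mathbf Q)$. In general it is only a class relative to the boundary. We show that it lifts nonetheless.

Let $\ell$ be the $\mathbf Q$-rank of $G$. For a parabolic $\mathbf Q$-subgroup $P$, let $N_P$ be the unipotent radical and $L_P=P/N_P$. Let $X\cong N_P(\mathbf R)\times A_P\times X_P$ be the horospherical decomposition. We use the following results of Borel and Serre [BS].

* The space $\overline X$ is a contractible manifold with corners, with interior $X$. The group $G(\mathbf Q)$ acts on it, and $\Gamma$ acts properly with compact quotient.
* The closed faces of codimension one form an equivariant, locally finite cover of $\partial\overline X$. Their nonempty intersections are contractible, and the nerve is the Tits building. So $\partial\overline X$ and the building have the same equivariant homology.
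* A torsion-free arithmetic subgroup of $L_P$ has cohomological dimension $\dim X_P-(\ell-\dim A_P)$.

**Proposition 3.2.** *If $\Gamma$ is neat, the map $H_{d-1}^\Gamma(\partial\overline X,\mathbf Q)\to H_{d-1}^{G(\mathbf Q)}(\partial\overline X,\mathbf Q)$ is zero.*

*Proof.* We may assume $\ell\ge1$. The idea is to divide by unipotent radicals, as in the reductive Borel–Serre categories of Clausen and Jansen [CJ]. This lowers the dimension for $\Gamma$, and does not change the homology for $G(\mathbf Q)$.

Consider pairs $P\subset Q$ of proper parabolic $\mathbf Q$-subgroups, ordered by
$$(P,Q)\le(P',Q')\iff P\subset P'\subset Q'\subset Q.$$
The realisation of this poset is a subdivision of the building. The conjugacy types of pairs form a finite poset $S$ of dimension $\ell-1$. If $s\le s'$ in $S$, a pair of type $s$ lies below exactly one pair of type $s'$.

For $\Lambda=\Gamma$ or $G(\mathbf Q)$, let $\mathcal A_\Lambda(s)$ be the groupoid given by the action of $\Lambda$ on pairs of type $s$. Then $H^\Lambda_*(\partial\overline X,\mathbf Q)$ is the rational homology $H_*(\mathcal A_\Lambda)$ of the homotopy colimit of $s\mapsto\mathcal A_\Lambda(s)$.

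Let $\mathcal B_\Lambda(s)$ be the quotient groupoid in which arrows with target $(P,Q)$ are taken modulo $\Lambda\cap N_Q$. This is again a functor of $s$, since $Q'\subset Q$ implies $N_Q\subset N_{Q'}$. We get a commutative square
$$\begin{array}{ccc}H_{d-1}(\mathcal A_\Gamma)&\longrightarrow&H_{d-1}(\mathcal A_{G(\mathbf Q)})\\ \downarrow&&\downarrow\\ H_{d-1}(\mathcal B_\Gamma)&\longrightarrow&H_{d-1}(\mathcal B_{G(\mathbf Q)}).\end{array}$$
It suffices to prove the two assertions below.

*The group $H_{d-1}(\mathcal B_\Gamma)$ is zero.* The automorphism group of $(P,Q)$ is $(\Gamma\cap P)/(\Gamma\cap N_Q)$. It is an extension of a torsion-free arithmetic subgroup of $L_P$ by a lattice of $(N_P/N_Q)(\mathbf R)$. Its cohomological dimension is therefore at most
$$\dim N_P-\dim N_Q+\dim X_P+\dim A_P-\ell=d-\ell-\dim N_Q\le d-\ell-1.$$
Consider the spectral sequence $H_a(S,H_b(\mathcal B_\Gamma(s)))\Rightarrow H_{a+b}(\mathcal B_\Gamma)$. A nonzero term has $a\le\ell-1$ and $b\le d-\ell-1$, so $a+b\le d-2$.

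*The right vertical arrow is an isomorphism.* It is enough to check that $P(\mathbf Q)$ and $P(\mathbf Q)/N_Q(\mathbf Q)$ both map to $L_P(\mathbf Q)$ by rational homology isomorphisms.

Let $N$ be $N_P$ or $N_P/N_Q$. Choose a central cocharacter $\lambda$ of a Levi subgroup of $P$, defined over $\mathbf Q$, with positive weights on $\mathrm{Lie}\,N_P$. The central series of $N$ gives $H_b(N(\mathbf Q),\mathbf Q)$ a finite filtration whose graded pieces are subquotients of $\bigwedge^b\mathrm{gr}\,\mathrm{Lie}\,N$. So for $b>0$, the operator $\lambda(2)-1$ is invertible on this space.

A central element acts trivially on group homology. Hence $H_a(L_P(\mathbf Q),H_b(N(\mathbf Q),\mathbf Q))=0$ for $b>0$. The Hochschild–Serre spectral sequence finishes the proof. ∎

**Proposition 3.3.** *There is $z_\Gamma\in H_d(G(\mathbf Q),\mathbf Q)$ such that $\mathbf{Vol}(\Gamma\backslash X)=\langle\omega_X\rangle(z_\Gamma)$.*

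*Proof.* By Lemma 1.1 we may assume that $\Gamma$ is neat. Note that a weight for a subgroup, divided by the index, is a weight for $\Gamma$.

The space $\overline X$ is covered by the corners $N_P(\mathbf R)\times[0,\infty[^{\dim A_P}\times X_P$. The gluing maps and the action of $G(\mathbf Q)$ extend semi-algebraic maps of $X$ by continuity, so they are semi-algebraic (compare [BKT]).

Let $C^{\rm sa}(\overline X)\supset C^{\rm sa}(\partial\overline X)$ be the normalised complexes of continuous simplices which are locally semi-algebraic in these charts. Corners can be straightened by piecewise linear maps. The argument of Lemma 1.2 (i) therefore shows that these complexes compute singular homology.

Let $\sigma$ be such a simplex of dimension $d$. For $x\in X\smallsetminus\sigma(\partial\Delta)$, let $\deg_\sigma(x)$ be the class of $\sigma$ in $H_d(\overline X,\overline X\smallsetminus\{x\})=\mathbf Q$. This function has bounded support, and it is locally constant outside a semi-algebraic set of dimension $<d$. We can thus put
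$$\nu(\sigma)=[\deg_\sigma,\omega_X]\in\mathcal P.$$

The cochain $\nu$ is $G(\mathbf Q)$-invariant by (R2). It vanishes on boundaries and on $C^{\rm sa}(\partial\overline X)$, because the local degree of such a chain is zero almost everywhere. So it defines a class in $H^d_{G(\mathbf Q)}(\overline X,\partial\overline X;\mathcal P)$. By (1.4), the image of this class in $H^d(G(\mathbf Q),\mathcal P)$ is $\langle\omega_X\rangle$.

Choose $c\in C_d^{\rm sa}(\overline X)$ representing the fundamental class of $\Gamma\backslash\overline X$ relative to its boundary. Then $\deg_c$ is a Shintani weight, so $\nu(c)=\mathbf{Vol}(\Gamma\backslash X)$.

By Proposition 3.2, the image of $c$ in $H_d^{G(\mathbf Q)}(\overline X,\partial\overline X;\mathbf Q)$ has zero boundary. It therefore comes from a class $z_\Gamma\in H_d^{G(\mathbf Q)}(\overline X,\mathbf Q)=H_d(G(\mathbf Q),\mathbf Q)$, and $\nu(c)=\langle\omega_X\rangle(z_\Gamma)$. ∎

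### 3.3. Proof of Theorem 0.3

The covolume has nonzero value, so Propositions 3.1 and 3.3 give
$$\mathbf{Vol}(\Gamma\backslash X)\sim\boldsymbol\pi^m\prod_k\mathbf R_k(V_k).$$

A Shintani weight on $X$ pulls back to one on $G(\mathbf R)$. The Iwasawa decomposition is a Nash diffeomorphism $G(\mathbf R)\cong X\times K$, under which the Haar form is a product. By Proposition 1.6 (ii),
$$\mathbf{Vol}(\Gamma\backslash G(\mathbf R))\sim\boldsymbol\pi^{\,m+(\dim K+\mathrm{rk}\,K)/2}\prod_k\mathbf R_k(V_k).$$

Since $\dim G=\sum_k(2k-1)\dim V_k$, we have $2m+\dim K=\sum_k(2k-1)\dim V_k^+$. As $\mathrm{rk}\,K=\sum_k\dim V_k^+$, the exponent of $\boldsymbol\pi$ is $\sum_kk\dim V_k^+$. This proves (i).

For (ii), decompose each $V_k\otimes\overline{\mathbf Q}$ into characters. In the formula of (i), a character $\psi$ contributes $\boldsymbol\pi^k$ if $\psi(-1)=(-1)^k$, and $\mathbf R_k(\psi)$ otherwise. By Proposition 2.4, this contribution is $\sim\mathbf L(\psi,k)$ in both cases. ∎

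## References

[Ay] J. Ayoub, *L'algèbre de Hopf et les groupes de Galois motiviques d'un corps de caractéristique nulle, I*, J. reine angew. Math. 693 (2014).

[BCK] F. Beukers, E. Calabi, J. Kolk, *Sums of generalized harmonic series and volumes*, Nieuw Arch. Wisk. 11 (1993).

[BKT] B. Bakker, B. Klingler, J. Tsimerman, *Tame topology of arithmetic quotients and algebraicity of Hodge loci*, J. Amer. Math. Soc. 33 (2020).

[Bo1] A. Borel, *Stable real cohomology of arithmetic groups*, Ann. Sci. ENS 7 (1974).

[Bo2] A. Borel, *Cohomologie de $\mathrm{SL}_n$ et valeurs de fonctions zêta aux points entiers*, Ann. Scuola Norm. Sup. Pisa 4 (1977).

[Br] F. Brown, *Bordifications of the moduli spaces of tropical curves and abelian varieties, and unstable cohomology of $\mathrm{GL}_g(\mathbf Z)$ and $\mathrm{SL}_g(\mathbf Z)$*, arXiv (2023).

[BS] A. Borel, J.-P. Serre, *Corners and arithmetic groups*, Comment. Math. Helv. 48 (1973).

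[Bu] J. I. Burgos Gil, *The regulators of Beilinson and Borel*, CRM Monograph Series 15, 2002.

[Ca] H. Cartan, *La transgression dans un groupe de Lie et dans un espace fibré principal*, Colloque de topologie, Bruxelles, 1950.

[CJ] D. Clausen, M. Ø. Jansen, *The reductive Borel–Serre compactification as a model for unstable algebraic K-theory*, Selecta Math. 30 (2024).

[Co] P. Colmez, *La méthode de Shintani et ses variantes*, arXiv (2024).

[DF] F. Diaz y Diaz, E. Friedman, *Signed fundamental domains for totally real number fields*, Proc. London Math. Soc. 108 (2014).

[DFr] C. Dupont, J. Fresán, *A construction of the polylogarithm motive*, arXiv (2023).

[DG] P. Deligne, A. Goncharov, *Groupes fondamentaux motiviques de Tate mixte*, Ann. Sci. ENS 38 (2005).

[DM] J. Doolittle, A. McDonough, *Fragmenting any parallelepiped into a signed tiling*, arXiv (2023).

[Du] J. L. Dupont, *Simplicial de Rham cohomology and characteristic classes of flat bundles*, Topology 15 (1976).

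[GHV] W. Greub, S. Halperin, R. Vanstone, *Connections, curvature, and cohomology*, vol. III, Academic Press, 1976.

[Go] A. Goncharov, *Volumes of hyperbolic manifolds and mixed Tate motives*, J. Amer. Math. Soc. 12 (1999).

[Gr] B. Gross, *On the motive of a reductive group*, Invent. Math. 130 (1997).

[Hu] A. Huber, *Realization of Voevodsky's motives*, J. Algebraic Geom. 9 (2000); corrigendum, 13 (2004).

[KKK] I. Kim, S. Kim, T. Kuessner, *Homological and Bloch invariants for $\mathbf Q$-rank one spaces and flag structures*, arXiv.

[KZ] M. Kontsevich, D. Zagier, *Periods*, in Mathematics Unlimited – 2001 and Beyond, Springer, 2001.

[La] R. P. Langlands, *The volume of the fundamental domain for some arithmetical subgroups of Chevalley groups*, Proc. Sympos. Pure Math. 9 (1966).

[MV] F. Morel, V. Voevodsky, *$\mathbf A^1$-homotopy theory of schemes*, Publ. Math. IHÉS 90 (1999).

[Vo] V. Voevodsky, *Cancellation theorem*, Doc. Math., extra volume Suslin (2010).
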